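# The eighth moment of modular L-functions ordered by conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Katz–Sarnak philosophy predicts that newforms of fixed weight, ordered by conductor, are modeled by orthogonal matrices. We prove the resulting conjecture for the harmonically weighted moments of their central L-values, up to and including the eighth, with no unproved hypothesis. The error term saves a power up to the seventh moment, and a power of the logarithm for the eighth. The result also covers families of automorphic forms on definite quaternion algebras over $\mathbf Q$.

## 1. Introduction

### 1.1. Statement of results

Lesesvre [Le] orders the automorphic representations of a definite quaternion algebra by conductor. He shows that their low-lying zeros have orthogonal symmetry for test functions with Fourier support in $(-2/3,2/3)$, and points to the off-diagonal terms of the trace formula as the obstacle to going further. The orthogonal model also predicts all moments of the central values, whose main terms involve these off-diagonal terms. We establish this prediction for Dirichlet polynomials as long as the fourth power of the conductor.

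Fix an even $k\ge4$ and a squarefree $D\ge1$. Let $\mathcal A$ be the set of normalized newforms $f$ of weight $k$ and trivial nebentypus whose level $q_f$ is divisible exactly once by each $p\mid D$. For $D=1$ this is the weight $k$ part of the universal family of $\mathrm{PGL}(2)$. Suppose $D$ is the discriminant of a definite quaternion algebra $B$. Then $\mathcal A$ corresponds, by Jacquet–Langlands, to the weight $k$ automorphic representations of $PB^\times$ whose components at $p\mid D$ are unramified characters. Put
$$h_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\Big(\int_{\Gamma_0(q_f)\backslash\mathbf H}|f|^2y^{k-2}\,dx\,dy\Big)^{-1},$$
$$\Lambda(z,f)=q_f^{z/2}\gamma(z)L(\tfrac12+z,f),\qquad \gamma(z)=\frac{\Gamma(k/2+z)}{(2\pi)^z\Gamma(k/2)},$$
so that $\Lambda(z,f)=\pm\Lambda(-z,f)$. Let $\Psi$ be smooth with compact support in $(0,\infty)$, with Mellin transform $\widetilde\Psi$. For $\alpha\in\mathbf C^r$ we study
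$$\mathcal M(\alpha)=\sum_{f\in\mathcal A}h_f\,\Psi(q_f/Q)\prod_{i=1}^r\Lambda(\alpha_i,f).$$

Write $\langle\alpha\rangle=\sum_i\alpha_i$ and $\zeta_*(\alpha)=\prod_{i<j}\zeta(1+\alpha_i+\alpha_j)$, with Euler factors $\zeta_{*,p}$. For $p\nmid D$ let
$$I_p(\alpha)=\frac{p-1}{2p^2}\sum_\pm\prod_i\big(1\pm p^{-1-\alpha_i}\big)^{-1}+\frac2\pi\int_0^\pi\frac{\sin^2t\;dt}{\prod_i(1-2p^{-1/2-\alpha_i}\cos t+p^{-1-2\alpha_i})}+\frac1{p^2}-\frac1{p^3(p^2-1)}.$$
For $p\mid D$ keep only the first term. The product
$$\mathfrak a(\alpha)=\prod_p(1-1/p)\,\zeta_{*,p}(\alpha)^{-1}I_p(\alpha)$$
has factors $1+O(p^{-3/2})$ for $|\mathrm{Re}\,\alpha_i|\le1/10$, and $\mathfrak a(0)>0$. Let $\mathcal E$ be the group of $\sigma\in\{\pm1\}^r$ with $\prod_i\sigma_i=1$. The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith [CFKRS1] predicts the main term
$$\mathcal P(\alpha)=\sum_{\sigma\in\mathcal E}\mathcal D(\sigma\alpha),\qquad \mathcal D(\alpha)=\widetilde\Psi\big(1+\tfrac{\langle\alpha\rangle}2\big)Q^{1+\langle\alpha\rangle/2}\,\zeta_*(\alpha)\,\mathfrak a(\alpha)\prod_i\gamma(\alpha_i).$$
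The poles of the summands cancel (Lemma 7.1).

**Theorem 1.1.** *Let $2\le r\le8$ and $A\ge1$. There is $\delta>0$ such that, for every $\varepsilon>0$ and uniformly for $|\alpha_i|\le A/\log Q$, as $Q\to\infty$,*
$$\mathcal M(\alpha)=\mathcal P(\alpha)+\begin{cases}O(Q^{1-\delta})&\text{if } r\le7,\\ O\big(Q(\log Q)^{20+\varepsilon}\big)&\text{if } r=8.\end{cases}$$

**Corollary 1.2.** *With the same error terms, $\sum_{f\in\mathcal A}h_f\Psi(q_f/Q)L(\frac12,f)^r$ equals $Q$ times a polynomial in $\log Q$, whose top term is*
$$\widetilde\Psi(1)\,\mathfrak a(0)\,g_r\,(\log Q)^{r(r-1)/2},\qquad g_r=2^{r-1}\prod_{j=1}^{r-1}\frac{j!}{(2j)!}.$$
*In particular, with $\mathfrak a$ taken for $r=8$,*
$$\sum_{f\in\mathcal A,\ q_f\le Q}h_f\,L(\tfrac12,f)^8\sim \mathfrak a(0)\,g_8\,Q(\log Q)^{28}.$$

### 1.2. Moments and type of symmetry

#### 1.2.1. Moments for matrices

The $g_r$ are the Keating–Snaith constants of the orthogonal group [KS]. More generally, average $\prod_i e^{x_i/2}\det(1-e^{-x_i/2N}U)$ over $U\in\mathrm O(2N)$ and divide by $(2N)^{r(r-1)/2}$. By [CFKRS2], the result tends to
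$$\sum_{\sigma\in\mathcal E}e^{\langle\sigma x\rangle/2}\prod_{i<j}(\sigma_ix_i+\sigma_jx_j)^{-1}.$$
Theorem 1.1 gives the same limit for $\mathcal M(x/\log Q)$, suitably normalized. On the scale of their low-lying zeros, the L-functions of $\mathcal A$ thus correlate like orthogonal characteristic polynomials up to order eight.

#### 1.2.2. Moments for L-functions

For prime level, the fourth moment was evaluated by Kowalski, Michel and VanderKam [KMV]. Upper bounds for the fifth are due to Kıral and Young [KY] and to Blomer and Khan [BK]. We know of no published asymptotic formula beyond the fourth moment for trivial nebentypus in the level aspect.

For $\Gamma_1(q)$, Chandee and Li evaluated the sixth moment with a short average on the critical line [CL1], and bounded the eighth [CL2]. The eighth moment of Dirichlet L-functions, averaged over the modulus, is known with such a short average [CL3, CLMR].

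The closest work is that of Baluyot, Chandee and Li [BCL]. For our family with $D=1$ they obtained the one-level density with support $(-4,4)$ under GRH, and they name the sixth and eighth moments as intended applications of their method. The families of fixed sign are treated in [CLM].

*Remarks.*

(i) We start from the complementary level trick of [BCL], in the form of an exact reciprocity in the spirit of [BK]. The use of multiple Dirichlet series and of Bochner's theorem follows Diaconu, Goldfeld and Hoffstein [DGH]. Asymptotics with a logarithmic saving at the limit of a large sieve were obtained for other families in [CL3, CLMR, Li, SS].

(ii) GRH is replaced by a large sieve inequality with constant $(R^2+N)(\log 2RN)^2$ for conductors up to $R$. The general theorem of Pascadi and Thorner [PT] gives $R^4+N$ here, up to $(RN)^\varepsilon$, and Young [Y2] treats the Eisenstein series. Our proof combines the divisor-switching identity of the delta method [DFI] with a positivity property of Bessel transforms related to one in [BHM].

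(iii) Shifting every $\alpha_i$ by $a>0$ costs $Q^{ra/2}$, and the reciprocity gains $Q^{-4a}$. This is why the method stops at $r=8$.

(iv) The weights are harmonic and the base field is $\mathbf Q$. We do not enlarge the known support for the one-level density itself.

### 1.3. Organization of this article

Section 2 sets up the trace formula. Section 3 proves the large sieve and an upper bound for the eighth moment. Section 4 decomposes the generating series of the moments into basic series, whose reciprocity is established in Section 5. Section 6 continues the generating series, and Section 7 deduces the results.

## 2. Groundwork

### 2.1. Conventions

The letter $C$ denotes constants that may change from line to line. Constants may depend on $k,D,A,\Psi,\varepsilon$. We write $X\preccurlyeq Y$ when $X\ll(1+|\alpha|+|w|+|z|)^CY$, in whichever of these variables are present. Put $\nu(q)=q\prod_{p\mid q}(1+1/p)$ and $\theta=7/64$.

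We use two facts from complex analysis.

* *Bochner's theorem* [Hö, Theorem 2.5.10]. A holomorphic function on the tube over a connected open subset of $\mathbf R^n$ extends to the tube over the convex hull. The extension takes no new values, so bounded functions stay bounded.
* *Division.* Let $g$ be holomorphic on a polydisc of radius $\rho$, and let $\mathcal V$ be a product of $n$ linear forms $\alpha_i\pm\alpha_j$. Then $g\ll_n\rho^{-n}\sup|\mathcal Vg|$ at the center. This follows from the maximum principle, one factor at a time.

**Lemma 2.1.** *Fix $C_0\ge1$. For small $\eta>0$ and $\beta=1/\log(1/\eta)$,*
$$\prod_{p\mid q}(1+C_0p^{\beta-1})\ll q^{\eta/2}(\log1/\eta)^{C}.$$

*Proof.* For $p>\eta^{-2}$ the factor is at most $p^{\eta/2}$. For $p\le\eta^{-2}$ we have $p^\beta\le e^2$, and Mertens' estimate applies. ∎

### 2.2. Trace formula

Let $\mathcal X$ consist of the cuspidal representations of $\mathrm{PGL}(2,\mathbf A_{\mathbf Q})$ and the unitary Eisenstein representations $\chi|\cdot|^{it}\boxplus\chi^{-1}|\cdot|^{-it}$. Let $\mathcal X_0$ be the Eisenstein part with $\chi$ trivial, and put $\mathcal X'=\mathcal X\setminus\mathcal X_0$. For $\pi\in\mathcal X'$ the completed L-function is entire.

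Write $q_\pi$ for the level and $\lambda_\pi(n)$ for the Dirichlet coefficients. Put $T_\pi=k_\pi$ if $\pi$ is holomorphic of weight $k_\pi$, and $T_\pi=1+|t_\pi|$ if it has spectral parameter $t_\pi$. Set $C(\pi)=q_\pi T_\pi^2$. By Kim–Sarnak [Ki], $|\mathrm{Im}\,t_\pi|\le\theta$, and the Satake parameters $\xi^{\pm1}$ at $p\nmid q_\pi$ satisfy $p^{-\theta}\le|\xi|\le p^\theta$.

Let $\pi[q]$ be the space of classical forms of level $q$ in $\pi$. We normalize the inner product and the Fourier coefficients $\rho_F(n)$ so that the newform has norm one and coefficients $\lambda_\pi(n)$. Sums over $F\in\pi[q]$ run over an orthonormal basis.

Kuznetsov's formula ([IK, Theorem 16.5]; see [BK, Y1] for the Eisenstein basis) reads as follows. For $\varphi$ smooth and rapidly decaying at $0$ and $\infty$,
$$\sum_{c\equiv0\,(q)}\frac{S(m,n;c)}c\,\varphi\Big(\frac{4\pi\sqrt{mn}}c\Big)=\frac1{\nu(q)}\int_{\mathcal X}\widehat\varphi(\pi)\sum_{F\in\pi[q]}\rho_F(m)\overline{\rho_F(n)}\,d\pi.\tag{2.1}$$
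Here $\widehat\varphi(\pi)$ is
$$i^{k_\pi}\int_0^\infty J_{k_\pi-1}(x)\varphi(x)\frac{dx}x\qquad\text{or}\qquad\frac{i}{2\sinh\pi t_\pi}\int_0^\infty(J_{2it_\pi}-J_{-2it_\pi})(x)\varphi(x)\frac{dx}x .$$
The measure $d\pi$ is positive and independent of $q$. Up to positive constants, it gives a weight $k$ newform the mass $\nu(q_f)h_f$, and it is $|\zeta(1+2it)|^{-2}dt$ on $\mathcal X_0$. We put $d\mu=q_\pi\nu(q_\pi)^{-1}d\pi$.

For $b$ supported on $[N,2N]$, the large sieve of Deshouillers and Iwaniec [DI, Theorem 2] gives in particular
$$\frac1{\nu(q)}\int_{T_\pi\le T}\sum_{F\in\pi[q]}\Big|\sum_nb_n\rho_F(n)\Big|^2d\pi\ll\Big(T^2+\frac{N^2}q\Big)\|b\|_2^2.\tag{2.2}$$

### 2.3. The archimedean transform

Let $\varphi_w(x)=2\pi i^{-k}x^wJ_{k-1}(x)$. For $-3/2\le\mathrm{Re}\,w<1$, the Weber–Schafheitlin integral [Wa, §13.41] and the reflection formula give
$$\widehat{\varphi_w}(\pi)=G(w,\pi):=2^w\,\Gamma(1-w)\sin\frac{\pi w}2\prod_{j=1,2}\frac{\Gamma(z_j+w/2)}{\Gamma(z_j+1-w/2)}.\tag{2.3}$$
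Here $(z_1,z_2)=\big(\frac{|k-k_\pi|}2,\frac{k+k_\pi}2-1\big)$ for holomorphic $\pi$, and $z_j=\frac{k-1}2\pm it_\pi$ otherwise. By Stirling's formula, $(1-w)G(w,\pi)$ is holomorphic for $-3/2\le\mathrm{Re}\,w\le5/4$, and there
$$(1-w)G(w,\pi)\preccurlyeq T_\pi^{2\mathrm{Re}\,w-2}.\tag{2.4}$$

Formula (2.1) holds for $\varphi_w$ when $-3/2\le\mathrm{Re}\,w<0$. Indeed, $\varphi_w(x)e^{-\epsilon(\log x)^2}$ is a Gaussian average of the $\varphi_{w+iy}$. We may let $\epsilon\to0$ by dominated convergence, using Weil's bound on the left and (2.2), (2.4) on the right.

### 2.4. Oldforms

Let $\mathfrak c$ be the conductor exponent of $\pi_p$, and write $\lambda=\lambda_\pi$. Then $\lambda(p)=\pm p^{-1/2}$ if $\mathfrak c=1$, and $\lambda(p)=0$ if $\mathfrak c\ge2$. Put $\mathcal N=\sum_{j\ge0}\lambda(p^j)^2p^{-j}$. For $\mathfrak c=0$, $\mathfrak c=1$ and $\mathfrak c\ge2$ respectively, this equals
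$$\frac{1+1/p}{(1-1/p)(1-\xi^2/p)(1-\xi^{-2}/p)},\qquad\frac1{1-p^{-2}},\qquad1.$$

**Lemma 2.2.** *We have $\sum_{F\in\pi[q]}\rho_F(n)\overline{\rho_F(1)}=\prod_pK_{v_p(q)}(v_p(n))$. Here $K_e(j)=0$ for $e<\mathfrak c$, $K_{\mathfrak c}(j)=\lambda(p^j)$, and $K_e(j)=\mathcal N\mathbf 1_{j=0}$ for $e\ge\max(2,\mathfrak c)$. In the remaining case $\mathfrak c=0$, $e=1$,*
$$K_1(j)=\frac{\lambda(p^j)-\frac p{p+1}\lambda(p)\lambda(p^{j-1})}{1-p\lambda(p)^2/(p+1)^2}=\frac{1+1/p}{\xi-\xi^{-1}}\Big(\frac{\xi^{1-j}}{1-\xi^2/p}-\frac{\xi^{j-1}}{1-\xi^{-2}/p}\Big).\tag{2.5}$$

*Proof.* The space $\pi[q]$ is a tensor product of local spaces. In the Kirillov model, the local space of level $p^e$ is spanned by the sequences $j\mapsto\lambda(p^{j-i})$ with $0\le i\le e-\mathfrak c$ [Ca]. Its inner product is $\mathcal N^{-1}\sum_jp^{-j}W(j)\overline{W'(j)}$.

The sequence $K_e$ is the vector of this space representing $W\mapsto W(0)$. If $e\ge\max(2,\mathfrak c)$ the space contains $\mathbf 1_{j=0}$, which gives the stated value. In the last case, the unit vectors $\lambda(p^j)$ and $\sqrt p\,\lambda(p^{j-1})$ have inner product $\sqrt p\,\lambda(p)/(p+1)$, and we invert their Gram matrix. ∎

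In particular $K_e(j)\ll(j+1)p^{j\theta}$, and $K_e(j)\ll j+1$ if $\pi_p$ is tempered. Petersson's formula takes the form
$$\Delta_q(n):=\mathbf 1_{n=1}+\sum_{c\equiv0\,(q)}\frac{S(n,1;c)}c\varphi_0\Big(\frac{4\pi\sqrt n}c\Big)=\frac1{\nu(q)}\sum_f\nu(q_f)h_f\prod_pK_{v_p(q)}(v_p(n)).\tag{2.6}$$
From now on, an unqualified sum over $f$ runs over all newforms of weight $k$.

Finally, let $\mathsf h_j$ and $\mathsf e_j$ be the complete and elementary symmetric polynomials in $x_1,\dots,x_r$, and put $E(y)=\prod_i(1-x_iy)$. For $\mathfrak c=0$, inserting $\lambda(p^j)=(\xi^{j+1}-\xi^{-j-1})/(\xi-\xi^{-1})$ gives
$$E(\xi)E(\xi^{-1})\sum_{j\ge0}\mathsf h_j\lambda(p^j)=1-\sum_{j=2}^r(-1)^j\mathsf e_j\lambda(p^{j-2}).\tag{2.7}$$

## 3. The large sieve

### 3.1. A positive identity

**Proposition 3.1.** *For $R,N\ge1$ and $b$ supported on $[N,2N]$,*
$$\int_{q_\pi T_\pi\le R}\Big|\sum_nb_n\lambda_\pi(n)\Big|^2d\mu(\pi)\ll(R^2+N)(\log2RN)^2\|b\|_2^2.$$

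*Proof.* By splitting the interval, we may assume that $b$ is supported on $[N,(1+\delta_1)N]$, with a small constant $\delta_1$ chosen at the end.

Let $\pi^\flat[d]$ be the orthogonal complement in $\pi[d]$ of the spaces $\pi[d']$ with $d'\mid d$ and $d'<d$. The local spaces increase with the level, so $\pi[q]$ is the orthogonal sum of the $\pi^\flat[d]$ with $d\mid q$. Write $\int_F$ for $\int_{\mathcal X}\sum_d\sum_{F\in\pi^\flat[d]}d\pi$.

*Step 1: a vanishing spectral sum.* Let $H$ be even, smooth and compactly supported, and put $\widetilde H(s)=\int H(u)e^{su}du$. The function
$$\Omega(s)=s\,e^{s^2}(1-s^2)\zeta(2+s)\zeta(2-s)\widetilde H(s)$$
is entire and odd. Hence $\psi(u)=\frac1{2\pi i}\int_{(2)}\Omega(s)e^{-su}ds$ is odd. Pairing $q$ with $c/q$ gives $\sum_{q\mid c}\psi(\log(q/\sqrt c))=0$ for every $c$.

Put $y=4\pi\sqrt{mn}$, multiply by $c^{-1}S(m,n;c)\varphi_{1/2}(y/c)$, and sum over $c$. This yields
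$$\int_{(2)}\Omega(s)y^{s/2}\sum_qq^{-s}\sum_{c\equiv0\,(q)}\frac{S(m,n;c)}c\varphi_{(1-s)/2}(y/c)\,ds=0.$$
We apply (2.1) and decompose $\pi[q]$; everything converges absolutely by (2.2) and (2.4). Comparing Euler factors gives
$$\sum_{q\equiv0\,(d)}\frac{q^{-s}}{\nu(q)}=\zeta(1+s)\Upsilon(s)\frac{d^{-s}}{\nu(d)}\sum_{g\mid d^\infty}\frac{\varrho(g)}{g^s},\qquad\Upsilon(s)=\prod_p\Big(1-\frac{p^{-s}}{p(p+1)}\Big),$$
where $\varrho(g)=\prod_p(p^2+p)^{-v_p(g)}\le g^{-2}$. We obtain
$$\int_F\rho_F(m)\overline{\rho_F(n)}\,W_F(y)=0,\qquad W_F(y)=\frac1{\nu(d)T_\pi}\sum_{g\mid d^\infty}\varrho(g)\,W_\pi\Big(\log\frac{gdT_\pi}{\sqrt y}\Big).\tag{3.1}$$
Here $W_\pi(u)=\frac1{2\pi i}\int_{(2)}\widetilde H(s)M_\pi(s)e^{-su}ds$, with
$$M_\pi(s)=e^{s^2}\cdot s\zeta(1+s)\cdot(1-s)\zeta(2-s)\cdot\zeta(2+s)\Upsilon(s)\cdot(1+s)G\big(\tfrac{1-s}2,\pi\big)T_\pi^{1+s}.$$

Put $M_\pi^*=M_\pi$ if $\pi$ is holomorphic of weight $k$. Otherwise the sine in (2.3) makes $M_\pi$ vanish at $s=1$, and we put $M_\pi^*=M_\pi/(1-s)$.

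The Euler product for $\zeta(2+s)\Upsilon(s)$ converges absolutely for $\mathrm{Re}\,s>-2$, and it is positive for real $s>-2$. Also $(x-1)\zeta(x)>0$ for $x>-2$. So (2.3) and Stirling's formula give the following, uniformly in $\pi$:

* $M_\pi^*$ is holomorphic and $O(e^{-|\mathrm{Im}\,s|^2/2})$ for $-3/2\le\mathrm{Re}\,s\le3$;
* $M^*_\pi(s)$ is positive and $\gg1$ for real $s\in[-1,5/4]$.

The real function $\mathsf k_\pi(v)=\frac1{2\pi i}\int_{(2)} M_\pi^*(s)e^{-sv}ds$ and its derivatives are therefore $O(\min(e^{-3v},e^{3v/2}))$. We have $W_\pi=H*\mathsf k_\pi$ in weight $k$, and $W_\pi=(H+H')*\mathsf k_\pi$ otherwise.

*Step 2: positivity.* Let $X=10+3\log RN$, $\sigma_0=1-1/X$ and $0<\delta_0\le1/8$. Put $H_0(u)=(\cosh\delta_0u)^{-\sigma_0/\delta_0}$. Let $H_1=H_0$ in weight $k$, and otherwise let
$$H_1=H_0+H_0'=(1-\sigma_0\tanh\delta_0u)H_0.$$
In both cases $H_1\ge H_0/X$. The slope $s_u=-(\log H_1)'(u)$ lies in $[-1,1+2\delta_0]$, and $(\log H_1)''=O(\delta_0)$. Hence $H_1(u-v)/H_1(u)$ equals $\exp(s_uv+O(\delta_0v^2))$ and is at most $e^{5|v|/4}$. It follows that
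$$V_\pi(u):=H_1*\mathsf k_\pi(u)=H_1(u)\big(M_\pi^*(s_u)+o(1)\big)\qquad(\delta_0\to0),$$
uniformly in $u$, $\pi$ and $X$. Fix $\delta_0$ so small that $V_\pi\gg H_1$. We also have $V_\pi^{(j)}\ll H_1$ and $H_0(u)\asymp e^{-\sigma_0|u|}$.

Take for $H$ the product of $H_0$ and an even smooth cutoff equal to $1$ on $[-X,X]$ and to $0$ outside $[-X-1,X+1]$. The decay of $\mathsf k_\pi$ gives, for $u\ge-X/3$ and $j\le3$,
$$W_\pi^{(j)}(u)=\mathbf 1_{u\le X}V_\pi^{(j)}(u)+O\big(e^{-X}\min(e^{3(u-X)/2},e^{-3(u-X)})\big).$$
Let $y_0=4\pi N$ and $u_F=\log(dT_\pi/\sqrt{y_0})$, so that $u_F\ge1-X/3$. Define
$$w_F^+=\frac1{\nu(d)T_\pi}\sum_{\substack{g\mid d^\infty\\ u_F+\log g\le X}}\varrho(g)H_1(u_F+\log g),\qquad w_F^-=\frac{e^{-X}\min(e^{u_F-X},e^{-3(u_F-X)})}{\nu(d)T_\pi}.$$
Summing over $g$ with $\varrho(g)\le g^{-2}$, we find $W_F(y_0)\ge C^{-1}w_F^+-Cw_F^-$. Moreover, the first three derivatives of $v\mapsto W_F(y_0e^{2v})$ on $[-1,1]$ are $O(w_F^++w_F^-)$.

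*Step 3: separation of variables.* Let $\mathfrak B^\pm$ be the supremum of $\int_Fw_F^\pm|\sum_nb_n\rho_F(n)|^2$ over unit vectors $b$ on our interval. Put $Y=e^X\sqrt{y_0}$. The weight $w_F^+$ vanishes for $dT_\pi>Y$, so $\mathfrak B^+$ is finite by (2.2). Again by (2.2),
$$\mathfrak B^-\ll e^{-X}\sum_d\sum_{T=2^i}\frac1T\min\Big(\frac{dT}Y,\frac{Y^3}{(dT)^3}\Big)\Big(T^2+\frac{N^2}d\Big)\ll e^{-X}(Y\log Y+N^2)\ll X\sqrt N.$$

Put $v_n=\frac14\log(n/N)\in[0,\delta_1]$. Taylor's formula and Fourier inversion give
$$W_F(4\pi\sqrt{mn})=W_F(y_0)+(v_m+v_n)\int_{\mathbf R}\phi_F(x)e^{ix(v_m+v_n)}dx,\qquad\phi_F(x)\ll\frac{w_F^++w_F^-}{1+x^2}.$$
Sum (3.1) against $b_m\overline{b_n}$, apply Cauchy–Schwarz to the second term, and take the supremum over $b$. This gives $\mathfrak B^+\le C\delta_1\mathfrak B^++C\mathfrak B^-$. For small $\delta_1$ we conclude that $\mathfrak B^+\ll X\sqrt N$.

If $F$ is the newform of $\pi$ and $q_\pi T_\pi\le R$, the term $g=1$ gives
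$$w_F^+\gg\frac{e^{-|u_F|}}{X\nu(q_\pi)T_\pi}\gg\frac{q_\pi}{\nu(q_\pi)}\cdot\frac{\sqrt N}{X(R^2+N)}.$$
The proposition follows. ∎

### 3.2. An upper bound for the eighth moment

Taking $N=1$ shows that $\{C(\pi)\le R\}$ has $\mu$-measure $O(R^2(\log2R)^2)$.

**Proposition 3.2.** *For $R\ge2$ and $\mathrm{Re}\,z\ge0$,*
$$\int_{\pi\in\mathcal X',\ C(\pi)\le R}\big|z^3L(\tfrac12+z,\pi)\big|^8d\mu(\pi)\preccurlyeq R^2(\log R)^{19+\varepsilon}.$$

*Proof.* The bound is trivial for $\mathrm{Re}\,z\ge1$. By Phragmén–Lindelöf, applied to $z^{12}L(\frac12+z,\pi)^4$ as a function with values in $L^2(d\mu)$, we may assume $\mathrm{Re}\,z=0$. We may also assume that $R$ is large.

Let $L^*$ be the completed L-function. Cauchy's theorem and the functional equation give
$$z^{12}L^*(\tfrac12+z)^4=\sum_\pm\frac1{2\pi i}\int_{(2)}L^*(\tfrac12\pm z+u)^4(u^2-z^2)^6e^{u^2}\frac{du}u .$$
Expanding the Euler product, we write
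$$L(s,\pi)^4=\zeta(2s)^6\sum_{d\text{ squarefree}}c_\pi(d,s)\sum_{N=2^i}S_{d,N}(s),\qquad S_{d,N}(s)=\sum_{\substack{N\le n<2N\\(n,d)=1}}\frac{\tau_4(n)\lambda_\pi(n)}{n^s}.$$
The coefficient $c_\pi$ is multiplicative in $d$, with
$$c_\pi(p,s)=L_p(s,\pi)^4(1-p^{-2s})^6-\sum_j\tau_4(p^j)\lambda_\pi(p^j)p^{-js}.$$
For $\mathrm{Re}\,s\ge1/2$ this is $O(p^{-4/3})$ if $p\nmid q_\pi$, by (2.7), and $O(p^{-1})$ if $p\mid q_\pi$.

For $N\le R^2$, move the contour to $\mathrm{Re}\,u=\sigma_N=1/\log R$. For $N>R^2$, keep $\sigma_N=2$. The factor $(u^2-z^2)^6$ cancels the pole of $\zeta(1\pm2z+2u)^6$. Stirling's formula then gives
$$z^{12}L(\tfrac12+z,\pi)^4\preccurlyeq\sum_\pm\sum_NR^{2\sigma_N}\int_{(\sigma_N)}\sum_d\big|c_\pi(d,s)S_{d,N}(s)\big|\,e^{-|\mathrm{Im}\,u|^2/2}\frac{|du|}{|u|},$$
where $s=\frac12\pm z+u$. With $\beta=1/\log\log R$, Cauchy–Schwarz and Lemma 2.1 bound the square of the sum over $d$ by
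$$(\log\log R)^C\sum_dd^{-1-\beta}|S_{d,N}(s)|^2.$$
By Minkowski's inequality and Proposition 3.1, the $L^2(d\mu)$ norm of $z^{12}L(\frac12+z,\pi)^4$ is
$$\preccurlyeq(\log\log R)^C\sum_N\Big(\frac{R^2}N\Big)^{\sigma_N}\Big((R^2+N)(\log RN)^2(\log2N)^{15}\Big)^{1/2}\ll R(\log R)^{19/2}(\log\log R)^C.\qquad∎$$

## 4. Decomposition of the family

### 4.1. The basic series

Put $\mathbf L(\alpha,\pi)=\prod_iL(\frac12+\alpha_i,\pi)$, with Euler factors $\mathbf L_p$. The generating series of the moments is
$$Z(\alpha,w)=\sum_{f\in\mathcal A}h_f\,q_f^{-w}\,\mathbf L(\alpha,f).$$
We have $|\mathbf L|\le1+\sum_i|L(\frac12+\alpha_i)|^8$. By Proposition 3.2, the series converges absolutely in
$$\mathcal R_1=\{\mathrm{Re}\,\alpha_i>0,\ \mathrm{Re}\,w>1\}.$$

Let $\tau_\alpha(n)=\sum_{n_1\cdots n_r=n}\prod_in_i^{-1/2-\alpha_i}$. An *index* is a triple $\mathbf d=(d,m,\ell)$ with $d$ squarefree, $m\mid d^2$ and $\ell\mid d^\infty$. Its size is $|\mathbf d|=d\ell$. For $\mathrm{Re}\,\alpha_i$ large and $\mathrm{Re}\,w>1$, define the basic series
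$$Z_{\mathbf d}(\alpha,w)=\sum_{q\equiv0\,(m)}q^{-w}\sum_{(n,d)=1}\tau_\alpha(n)\Delta_q(\ell n).$$
Introduce the following functions of $\pi_p$:
$$\omega_p=\frac{p^{-\mathfrak cw}}{\nu(p^{\mathfrak c})},\qquad U_p(e,j)=\sum_{e'\ge e}\frac{p^{-e'w}}{\nu(p^{e'})}K_{e'}(j),\qquad B_p=\sum_{j\ge0}\tau_\alpha(p^j)U_p(0,j).$$
By (2.6),
$$Z_{\mathbf d}=\sum_f\nu(q_f)h_f\,\mathbf B_{\mathbf d}(f;\alpha,w),\qquad\mathbf B_{\mathbf d}=\prod_{p\nmid d}B_p\prod_{p\mid d}U_p(v_p(m),v_p(\ell)).\tag{4.1}$$

Suppose $\mathrm{Re}\,\alpha_i\ge0$ and $\mathrm{Re}\,w\ge9/10$. Then $\mathbf L_p\asymp1$, and the terms $e'>\mathfrak c$ contribute $O(|\omega_p|p^{-19/10})$ to $B_p$. Using (2.7) with $x_i=p^{-1/2-\alpha_i}$, we get
$$\frac{B_p}{\omega_p\mathbf L_p}=\begin{cases}\zeta_{*,p}^{-1}+O(p^{-4/3})&\mathfrak c=0,\\1+O(p^{-4/3})&\mathfrak c\ge1,\end{cases}\qquad U_p(e,j)\ll|\omega_p|\,\frac{(j+1)p^{j\theta}}{p^{\max(e-\mathfrak c,0)}}.\tag{4.2}$$
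For $\mathfrak c=0$ these estimates hold throughout $p^{-\theta}\le|\xi|\le p^\theta$. The factor $p^{j\theta}$ may be omitted for tempered $\pi_p$.

Thus $\mathbf B_{\mathbf d}$ is $q_\pi^{-w}\nu(q_\pi)^{-1}\mathbf L(\alpha,\pi)/\zeta_*(\alpha)$ times an Euler product that converges absolutely on $\mathcal R_1$. Together with Proposition 3.2, this continues (4.1) to $\mathcal R_1$.

### 4.2. Sieving to newforms

Let $Z_p=\omega_p\mathbf L_p$, except that $Z_p=0$ if $p\mid D$ and $\mathfrak c\ne1$. Then $Z=\sum_f\nu(q_f)h_f\prod_pZ_p$.

**Lemma 4.1.** *For $\mathrm{Re}\,\alpha_i>0$ and $\mathrm{Re}\,w>9/10$ there are holomorphic functions $\kappa_p(e,j)$ of $(\alpha,w)$ such that, for all tempered $\pi_p$,*
$$\zeta_{*,p}^{-1}Z_p=B_p+\sum_{e=0}^2\sum_{j\ge0}\kappa_p(e,j)U_p(e,j).$$
*They satisfy $\kappa_p(0,j)\ll p^{-4/3-j\theta}$, and $\kappa_p(e,j)\ll p^{-1-j\theta}$ for $e=1,2$.*

*Proof.* We match the two sides successively for $\mathfrak c\ge2$, $\mathfrak c=1$ and $\mathfrak c=0$. Assume $p\nmid D$. For $p\mid D$ the same steps apply, and the powers of $p$ lost are absorbed by the constants.

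For $\mathfrak c\ge2$ we have $B_p=U_p(2,0)=\omega_p/(1-p^{-1-w})$. Hence $\zeta_{*,p}^{-1}Z_p-B_p=\kappa U_p(2,0)$, with $\kappa=(1-p^{-1-w})\zeta_{*,p}^{-1}-1\ll p^{-1}$. Subtract this function.

For $\mathfrak c=1$, what remains is $\omega_p(\zeta_{*,p}^{-1}-1)\mathbf L_p$ plus a term $O(|\omega_p|p^{-19/10})$ independent of the sign of $\lambda(p)$. So it equals $\omega_p(\kappa'+\kappa''\lambda(p))$, with $\kappa'\ll p^{-1}$ and $\kappa''\ll p^{-3/2}$. The function $U_p(1,j)-U_p(2,j)$ equals $\omega_p\lambda(p^j)$ for $\mathfrak c=1$ and vanishes for $\mathfrak c\ge2$. Subtract the corresponding combination with $j=0,1$.

For $\mathfrak c=0$, what remains is holomorphic in $p^{-\theta}\le|\xi|\le p^\theta$ and invariant under $\xi\mapsto\xi^{-1}$. It is $O(p^{-4/3})$ by (4.2). Expanding its product with $\xi-\xi^{-1}$ in a Laurent series writes it as $\sum_j\kappa_j\lambda(p^j)$, with $\kappa_j\ll p^{-4/3-j\theta}$. Finally, $U_p(0,j)-U_p(1,j)$ equals $\lambda(p^j)$ for $\mathfrak c=0$ and vanishes otherwise. ∎

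Put $\kappa(\mathbf d)=\prod_{p\mid d}\kappa_p(v_p(m),v_p(\ell))$. The local components of holomorphic newforms are tempered. So for $0<\beta\le1/20$ and $(\alpha,w)\in\mathcal R_1$, multiplying the local bounds gives
$$\sum_{\mathbf d}|\mathbf d|^\beta\,\big|\kappa(\mathbf d)\,\nu(q_f)\,\mathbf B_{\mathbf d}(f;\alpha,w)\big|\ll q_f^{-\mathrm{Re}\,w}\Big|\frac{\mathbf L(\alpha,f)}{\zeta_*(\alpha)}\Big|\prod_{p\mid q_f}(1+Cp^{\beta-1}).\tag{4.3}$$
Only the size of $\kappa(\mathbf d)$ is used here. Hence (4.3) remains true if $\kappa(\mathbf d)$ is evaluated at any other point of its domain. Lemma 4.1 and (4.3) yield
$$Z=\zeta_*(\alpha)\sum_{\mathbf d}\kappa(\mathbf d)Z_{\mathbf d}\qquad\text{on }\mathcal R_1.\tag{4.4}$$

## 5. Reciprocity

Put $\alpha_i'=\alpha_i+w/2$ and
$$P(\alpha,w)=(w-1)\prod_{i<j}(w+\alpha_i+\alpha_j-1).$$
Consider the regions
$$\mathcal R_0=\{\mathrm{Re}\,\alpha_i>k,\ \mathrm{Re}\,w>-\tfrac32\},\qquad\mathcal R_2=\{\mathrm{Re}\,\alpha'_i>0,\ -\tfrac32<\mathrm{Re}\,w<-1\}.$$

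**Proposition 5.1.** *The function $PZ_{\mathbf d}$ extends holomorphically to the convex hull of $\mathcal R_0\cup\mathcal R_1\cup\mathcal R_2$. It has finite order when the real parts lie in a compact set. The residue of $Z_{\mathbf d}$ along $w=1$ is $\mathbf 1_{\ell=1}/m$. If $0<\eta<1/100$, $\mathrm{Re}\,w=-1-3\eta$ and $\eta/2\le\mathrm{Re}\,\alpha'_i\le1/4$, then*
$$PZ_{\mathbf d}\preccurlyeq(|\mathbf d|/\eta)^C.\tag{5.1}$$

*Proof.* The geometric side of (2.6) gives
$$Z_{\mathbf d}=\mathbf 1_{\ell=1}\frac{\zeta(w)}{m^w}+\sum_{(n,d)=1}\tau_\alpha(n)\sum_c\frac{S(\ell n,1;c)}c\,\varphi_0\Big(\frac{4\pi\sqrt{\ell n}}c\Big)\sum_{m\mid q\mid c}q^{-w}.$$
By Weil's bound and $J_{k-1}(x)\ll x^{k-1}$, the sums converge absolutely on $\mathcal R_0$. This gives the continuation to $\mathcal R_0$ and the residue.

Now let $-3/2<\mathrm{Re}\,w<-1$, with $\mathrm{Re}\,\alpha_i$ large. Replacing $q$ by $mc/q$ shows that
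$$\sum_{m\mid q\mid c}q^{-w}=(mc)^{-w}\sum_{m\mid q\mid c}q^{w}.$$
The factor $c^{-w}$ turns $\varphi_0$ into $(4\pi\sqrt{\ell n})^{-w}\varphi_w$. Applying (2.1) at level $q$ and Lemma 2.2, we obtain the reciprocity formula
$$Z_{\mathbf d}(\alpha,w)=\mathbf 1_{\ell=1}\frac{\zeta(w)}{m^w}+(4\pi m\sqrt\ell)^{-w}\int_{\mathcal X}G(w,\pi)\,\mathbf B_{\mathbf d}(\pi;\alpha',-w)\,d\pi.\tag{5.2}$$
The interchanges are justified by (2.2) and (2.4). We now continue the integral to $\mathcal R_2$. Assume $\mathrm{Re}\,\alpha_i'\ge\eta/2$.

*The part $\mathcal X'$.* By (4.2) and (2.4), it is
$$\preccurlyeq(|\mathbf d|/\eta)^C\int_{\mathcal X'}C(\pi)^{\mathrm{Re}\,w-1}|\mathbf L(\alpha',\pi)|\,d\mu(\pi).$$
We have $|\mathbf L(\alpha',\pi)|\ll1+\eta^{-24}\sum_i|\alpha_i'^3L(\frac12+\alpha_i',\pi)|^8$. By Proposition 3.2, this part is holomorphic on $\mathcal R_2$, has polynomial growth, and satisfies (5.1).

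*The part $\mathcal X_0$.* Put $s_i=\frac12+\alpha_i'$, $u=it$, $\xi=p^u$ and $x_i=p^{-s_i}$. Up to a constant, this part is
$$\frac1{2\pi i}\int_{(0)}\Theta(u)\,\frac{\prod_i\zeta(s_i+u)\zeta(s_i-u)}{\zeta(1+2u)\zeta(1-2u)}\,du.\tag{5.3}$$
Here $\Theta$ is $G(w,\pi)$ times the product over $p$ of the local factors of $\mathbf B_{\mathbf d}(\pi;\alpha',-w)$, each multiplied by $E(\xi)E(\xi^{-1})$. The function $\Theta$ is even, and it is holomorphic for $|\mathrm{Re}\,u|<1/2$. We claim that
$$\Theta(u)\preccurlyeq(|\mathbf d|/\eta)^C(1+|u|)^{-4}\tag{5.4}$$
if $|\mathrm{Re}\,u|\le\theta$, or if $u=1-s_i$ for some $i$ and $\theta\le\mathrm{Re}\,u<1/2$.

For $p\nmid d$, the term $e'=0$ is (2.7), which is $1+O(p^{-1-\eta})$ for all $|\mathrm{Re}\,u|\le1/2$. The terms $e'\ge1$ carry a factor $O(p^{-2e'})$. It therefore suffices to bound $E(\xi)E(\xi^{-1})\mathcal N$ and
$$E(\xi)E(\xi^{-1})\sum_j\mathsf h_jK_1(j)=\frac{1+1/p}{\xi-\xi^{-1}}\Big(\frac{\xi E(\xi)}{1-\xi^2/p}-\frac{\xi^{-1}E(\xi^{-1})}{1-\xi^{-2}/p}\Big).$$
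Both are $O(1)$ for $|\mathrm{Re}\,u|\le\theta$, by the first form of (2.5). At $u=1-s_i$ we have $x_i\xi=\xi^2/p$. So $E(\xi)$ cancels the only denominator that can be small, and both are again $O(1)$. For the same reason, a prime $p\mid d$ contributes $O((j+1)p^{j/2})$ with $j=v_p(\ell)$. Stirling's formula bounds $G$, and (5.4) follows.

Weyl's bound for the at most sixteen zeta factors in the numerator shows that (5.3) converges, since $16/6-4<-1$.

As $\mathrm{Re}\,s_i$ decreases through $1$, the poles $u=\pm(1-s_i)$ cross the contour. Let $T=10+2\max_i|s_i|$. Move the part $|\mathrm{Im}\,u|\le T$ of the contour to a line inside the classical zero-free region, at distance $\gg1/\log T$ from all these poles. The continuation of (5.3) is the integral over this contour, plus one term for each pole lying on the wrong side. By evenness, each such term equals
$$\frac{\Theta(1-s_i)}{\zeta(3-2s_i)}\prod_{j\ne i}\zeta(1+s_j-s_i)\,\zeta(s_i+s_j-1).$$
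The factor $\zeta(s_i-u)$ has cancelled $\zeta(1-2u)$, so zeros of $\zeta$ create no poles.

The poles $s_i+s_j=2$ are cancelled by $P$. The poles $s_i=s_j$ cancel in pairs, because the residues at colliding poles add up to a contour integral. After multiplication by $P$ and by $\prod_{i<j}(\alpha_i-\alpha_j)$, every term is $\preccurlyeq(|\mathbf d|/\eta)^C$, by (5.4). We divide by the last product on polydiscs of radius $\eta/10$. This gives (5.1) and polynomial growth on $\mathcal R_2$.

Finally, $\mathcal R_0\cup\mathcal R_1\cup\mathcal R_2$ is a connected tube. Apply Bochner's theorem to $\exp(w^2+\sum_i\alpha_i^2)PZ_{\mathbf d}$ over relatively compact connected subsets of its base. ∎

## 6. Continuation of the generating series

Put $a(\alpha)=\min_i\mathrm{Re}\,\alpha_i$.

**Proposition 6.1.** *There are constants $0<a_0<1/100$ and $c_0>0$ with the following properties.*

*(a) The function $PZ$ is holomorphic in*
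$$\mathcal S=\{0<\mathrm{Re}\,\alpha_i<a_0,\ \mathrm{Re}\,w>1-4a(\alpha)\}.$$
*It is $\preccurlyeq1$ when the real parts lie in a compact set. The residue of $Z$ along $w=1$ is $\zeta_*(\alpha)\mathfrak a(\alpha)$.*

*(b) Let $r=8$ and let $\eta$ be small. Suppose that $|\alpha_i-\alpha_j|\le2A\eta$, that $c_0/4\le a(\alpha)\log(1/\eta)\le c_0$, and that $\mathrm{Re}\,w=1-4a(\alpha)+5\eta$. Then $PZ\preccurlyeq\eta^{-20-\varepsilon}$.*

*Proof.* Fix $(\alpha^0,w^0)$ with $0<\mathrm{Re}\,\alpha_i^0<1/100$, and put $a=a(\alpha^0)$. Suppose $\mathrm{Re}\,w^0=1-4a+5\eta$ with $0<\eta<a$. Freeze the coefficients $\kappa(\mathbf d)$ at this point, write $\mathbf 1=(1,\dots,1)$, and consider
$$g_n(x)=\sum_{2^n\le|\mathbf d|<2^{n+1}}\kappa(\mathbf d)\,(PZ_{\mathbf d})(\alpha^0+x\mathbf 1,\,w^0-4x),\qquad\eta-a\le\mathrm{Re}\,x\le\tfrac12+2\eta-a.$$

On the left edge of this strip, the argument $(\alpha,w)$ lies in $\mathcal R_1$, with $a(\alpha)=\eta$ and $\mathrm{Re}\,w=1+\eta$. On the right edge it satisfies the hypotheses of (5.1). So $g_n$ is holomorphic and of finite order in the strip. On the right edge, $g_n\preccurlyeq(2^n/\eta)^{C_1}$ for some constant $C_1\ge1$.

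On the left edge, (4.3) gives $g_n\preccurlyeq2^{-n\beta}\mathfrak E$, for any $\mathfrak E\ge1$ such that
$$\sum_fh_f\,q_f^{-1-\eta}\Big|\frac{\mathbf L(\alpha,f)}{\zeta_*(\alpha)}\Big|\prod_{p\mid q_f}(1+Cp^{\beta-1})\preccurlyeq\mathfrak E$$
along that edge. The point $x=0$ lies at a fraction at most $2a$ of the width of the strip from the left edge. If $a\le\beta/(8C_1)$, Phragmén–Lindelöf therefore gives $g_n(0)\preccurlyeq2^{-n\beta/2}\eta^{-2C_1a}\mathfrak E$. Hence
$$\sum_{n\ge0}|g_n(0)|\preccurlyeq\beta^{-1}\eta^{-2C_1a}\,\mathfrak E.\tag{6.1}$$

For (a), take $\beta=1/20$ and $a_0=1/(160C_1)$. The product over $p\mid q_f$ is $O_\eta(q_f^{\eta/2})$, so Proposition 3.2 allows $\mathfrak E=O_\eta(1)$. The series (4.4), multiplied by $P$ and grouped dyadically, thus converges locally uniformly in $\mathcal S$. It provides the continuation and the bound.

For (b), take $\beta=1/\log(1/\eta)$ and $c_0=1/(8C_1)$. Then $\eta^{-2C_1a}\ll1$. On the left edge we have $|\alpha_i|\ge\eta$ and $|\alpha_i-\alpha_j|\le2A\eta$, so all the $|\alpha_i|$ are comparable. Since $1/\zeta(s)\ll|s-1|\log(2+|s|)$ for $\mathrm{Re}\,s\ge1$, it follows that
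$$\Big|\frac{\mathbf L(\alpha,f)}{\zeta_*(\alpha)}\Big|\preccurlyeq|\alpha_1|^{28}\,|\mathbf L(\alpha,f)|\preccurlyeq\sum_i\big|\alpha_i^3L(\tfrac12+\alpha_i,f)\big|^8.$$
By Lemma 2.1 and Proposition 3.2, we may take
$$\mathfrak E\ll(\log1/\eta)^C\sum_{R=2^j\ge 2}R^{-\eta/2}(\log R)^{19+\varepsilon}\ll\eta^{-20-2\varepsilon}.$$
Since $\zeta_*(\alpha^0)\preccurlyeq a^{-28}\ll(\log1/\eta)^{28}$, the bound (6.1) gives (b).

It remains to compute the residue. By Proposition 5.1 it equals
$$\zeta_*(\alpha)\prod_p\Big(1+\sum_{e=0}^2\kappa_p(e,0)p^{-e}\Big),\qquad w=1.$$
Define a measure $m_p$ on the tempered $\pi_p$ as follows:

* on $\mathfrak c=0$ it is the Sato–Tate measure;
* each of the two representations with $\mathfrak c=1$ has mass $(p^2-1)/2p$;
* the class $\mathfrak c=2$ has mass $p^2-p/(p-1)$;
* each class $\mathfrak c\ge3$ has mass $\nu(p^{\mathfrak c})(1-1/p)$.

Then $\int K_e(j)\,dm_p=\nu(p^e)\mathbf 1_{j=0}$. This is clear for $e=0$. For $e=1$, by (2.5), the Sato–Tate integral of $K_1(j)$ is the coefficient of $\xi^j$ in $(1+1/p)(1-\xi^2)/(1-\xi^2/p)$, and the class $\mathfrak c=1$ adds $(p-1/p)p^{-j/2}$ for even $j$. For $e\ge2$, the Sato–Tate integral of $\mathcal N$ is $p/(p-1)$, and the masses telescope.

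So at $w=1$ we have $(1-1/p)\int U_p(e,j)\,dm_p=\mathbf 1_{j=0}\,p^{-e}$. Integrating the identity of Lemma 4.1 gives
$$1+\sum_e\kappa_p(e,0)p^{-e}=(1-1/p)\,\zeta_{*,p}^{-1}\int Z_p\,dm_p.$$
The last integral is $I_p(\alpha)$. ∎

## 7. The moments

### 7.1. The main term

**Lemma 7.1.** *The function $\mathcal P$ is holomorphic, with polynomial growth, for $|\mathrm{Re}\,\alpha_i|<1/10$. The quotient $\mathcal P(0)/Q$ is a polynomial in $\log Q$ whose top term is the one in Corollary 1.2.*

*Proof.* Write $\mathcal D(\alpha)=Q^{1+\langle\alpha\rangle/2}\Phi(\alpha)/\prod_{i<j}(\alpha_i+\alpha_j)$. The function $\Phi$ is symmetric and holomorphic, with $\Phi(0)=\widetilde\Psi(1)\mathfrak a(0)$. Let $\mathcal V$ be the Vandermonde determinant and put $L=\frac12\log Q$. Then
$$\mathcal P(\alpha)=\frac Q{\mathcal V(\alpha_1^2,\dots,\alpha_r^2)}\sum_{\sigma\in\mathcal E}\mathcal V(\sigma\alpha)\Phi(\sigma\alpha)e^{L\langle\sigma\alpha\rangle}.$$
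The sum changes sign under $(\alpha_i,\alpha_j)\mapsto\pm(\alpha_j,\alpha_i)$, so it is divisible by the denominator. Polynomial growth follows by division.

At $\alpha=0$ we obtain a polynomial in $L$ of degree at most $r(r-1)/2$. Its top coefficient is found by replacing $\Phi$ by $\Phi(0)$. The sum then becomes
$$\tfrac12\Phi(0)\sum_\pm\det\big(\alpha_i^{j-1}e^{L\alpha_i}\pm(-\alpha_i)^{j-1}e^{-L\alpha_i}\big)_{i,j\le r}.$$
The determinant with the minus sign is odd in each $\alpha_i$ and contributes nothing at $0$. The other one, divided by $\mathcal V(\alpha_1^2,\dots,\alpha_r^2)$, tends to
$$2^rL^{r(r-1)/2}\det\Big(\frac1{(2i-j-1)!}\Big)=2^r(2L)^{r(r-1)/2}\prod_{j=1}^{r-1}\frac{j!}{(2j)!}.\qquad∎$$

### 7.2. Residues by symmetry

Set
$$Z^*(\alpha,v)=\sum_{f\in\mathcal A}h_f\,q_f^{-v}\prod_i\Lambda(\alpha_i,f)=Z\big(\alpha,v-\tfrac{\langle\alpha\rangle}2\big)\prod_i\gamma(\alpha_i).$$
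By the convexity bound, $Z^*$ is holomorphic on the tube $\mathcal T=\{|\mathrm{Re}\,\alpha_i|<a_0,\ \mathrm{Re}\,v>10\}$. It is invariant under $\mathcal E$, because the root number squares to one. So is the polynomial
$$P^*=\prod_{\sigma\in\mathcal E}\big(v-1-\tfrac12\langle\sigma\alpha\rangle\big),$$
which is divisible by $P(\alpha,v-\langle\alpha\rangle/2)$.

Let $\mathcal S^*$ be the region $\mathcal S$ in the variables $(\alpha,v)$. The tubes $\sigma\mathcal S^*$ are pairwise disjoint and all meet $\mathcal T$. By Proposition 6.1 and Bochner's theorem, $P^*Z^*$ extends to an $\mathcal E$-invariant holomorphic function on the convex hull of $\mathcal T$ and the $\sigma\mathcal S^*$.

The section of this hull by the hyperplane $v=1+\langle\alpha\rangle/2$ is connected. Hence the residue found in Proposition 6.1(a) is valid on the whole section. By invariance, for every $\sigma\in\mathcal E$,
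$$\operatorname*{Res}_{v=1+\langle\sigma\alpha\rangle/2}\widetilde\Psi(v)\,Q^vZ^*(\alpha,v)=\mathcal D(\sigma\alpha)\tag{7.1}$$
at generic points where this hyperplane meets the hull.

### 7.3. Proof of Theorem 1.1

The difference $\mathcal F=\mathcal M-\mathcal P$ is $\mathcal E$-invariant, holomorphic and of polynomial growth for $|\mathrm{Re}\,\alpha_i|<1/10$. We first bound it away from the origin, at points with $|\mathrm{Re}\,\alpha_i-a|\le A/\log Q$. The parameters are as follows.

* For $r\le7$, take $a=a_0/2$ and $\eta=a/20$.
* For $r=8$, take $a=c_0/(2\log\log Q)$ and $\eta=1/\log Q$, and assume also that $|\alpha_i-\alpha_j|\le2A\eta$.

Start from
$$\mathcal M(\alpha)=\frac1{2\pi i}\int_{(11)}\widetilde\Psi(v)\,Q^vZ^*(\alpha,v)\,dv,$$
and move the contour to the line on which $w=v-\langle\alpha\rangle/2$ has real part $1-4a(\alpha)+5\eta$. On this line,
$$\mathrm{Re}\,v=1+(\tfrac r2-4)a+5\eta+O(1/\log Q),\qquad|P|\gg a^{29}.$$
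By Proposition 6.1, the new integral is $\preccurlyeq\mathrm{Err}$, where
$$\mathrm{Err}=Q^{1-a/4}\quad(r\le7),\qquad\mathrm{Err}=Q(\log Q)^{20+\varepsilon}\quad(r=8).$$

Let $\mathcal P_j$ be the sum of the $\mathcal D(\sigma\alpha)$ over those $\sigma$ with exactly $j$ negative entries. It is symmetric in $\alpha$, so its simple poles along $\alpha_i=\alpha_{i'}$ cancel. Thus it is holomorphic for $0<\mathrm{Re}\,\alpha_i<1/10$. By (7.1), the poles crossed contribute $\mathcal P_0+\mathcal P_2$. This holds for generic $\alpha$, and hence for all $\alpha$ by continuity.

For $j\ge4$, each term of $\mathcal P_j$ is
$$\preccurlyeq a^{-28}\,Q^{1+(r/2-j)a}\prod_{\sigma_i\ne\sigma_{i'}}|\alpha_i-\alpha_{i'}|^{-1},$$
and the product has at most $16$ factors. Multiply by $\mathcal V(\alpha)$ and divide again on a polydisc of radius $1/\log Q$. For $r\le7$ this gives $\mathcal P_j\preccurlyeq Q^{1-a/2}(\log Q)^{21}$. For $r=8$, all differences $\alpha_i-\alpha_{i'}$ are $O(1/\log Q)$, so it gives $\mathcal P_j\preccurlyeq a^{-28}Q(\log Q)^{16}$. In both cases we conclude that
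$$\mathcal F(\alpha)\preccurlyeq\mathrm{Err}.\tag{7.2}$$

Now let $|\alpha_i^0|\le A/\log Q$.

If $r=8$, the element $-\mathbf 1$ lies in $\mathcal E$. So (7.2) bounds $\mathcal F(\alpha^0+z\mathbf 1)$ on both lines $\mathrm{Re}\,z=\pm a$. The maximum principle for $e^{z^2}\mathcal F(\alpha^0+z\mathbf 1)$ gives $\mathcal F(\alpha^0)\ll\mathrm{Err}$.

If $r\le7$, then (7.2) and invariance bound $\mathcal F$ on each tube $\mathrm{Re}\,\alpha=\mathrm{Re}\,\alpha^0+a\sigma$ with $\sigma\in\mathcal E$. By the three lines theorem, the function
$$x\mapsto\log\sup_{\mathrm{Re}\,\alpha=x}\Big|\exp\Big(\sum_i\alpha_i^2\Big)\mathcal F(\alpha)\Big|$$
is convex. The elements of $\mathcal E$ average to $0$, so again $\mathcal F(\alpha^0)\ll\mathrm{Err}$. This proves Theorem 1.1, with $\delta=a_0/8$. ∎

*Proof of Corollary 1.2.* The first assertion is Theorem 1.1 at $\alpha=0$, together with Lemma 7.1. For $r=8$ the terms are nonnegative. We may therefore approximate the characteristic function of $(1/2,1]$ from above and below by smooth functions $\Psi$, and sum over dyadic ranges. ∎
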